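\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\stx}{\mathfrak{X}}
\newcommand{\sty}{\mathfrak{Y}}
\newcommand{\sha}{\mathcal{A}}
\newcommand{\shb}{\mathcal{B}}
\newcommand{\shc}{\mathcal{C}}
\newcommand{\shd}{\mathcal{D}}
\newcommand{\she}{\mathcal{E}}
\newcommand{\shf}{\mathcal{F}}
\newcommand{\shk}{\mathcal{K}}
\newcommand{\shm}{\mathcal{M}}
\newcommand{\shn}{\mathcal{N}}
\newcommand{\sho}{\mathcal{O}}
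\newcommand{\shp}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\rhom}{R\mathcal{H}om}
\newcommand{\send}{\mathcal{E}nd}
\newcommand{\isoto}{\xrightarrow{\sim}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\can}{can}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\enum}{\end{enumerate}}

\begin{document}

\title{A decomposition theorem for holonomic modules on complex symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L\subset\stx\times\sty$ and $M\subset\sty$ be Lagrangian submanifolds
of complex symplectic manifolds, with $L\times_\sty M$ projective over $\stx$.
We prove that the convolution of the canonical deformation-quantization modules
along $L$ and $M$ satisfies the relative hard Lefschetz theorem and is the
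direct sum of its shifted cohomology modules. We prove that these modules are
semisimple when the image of $L\times_\sty M$ is projective, and also in the
conic case. No transversality is assumed, and the singularities of the image
are arbitrary.
\end{abstract}

\section*{Introduction}
{\renewcommand{\thefootnote}{}%
\footnotetext{Mathematics Subject Classification: 53D55, 32C38, 32S35}}

A complex symplectic manifold $\stx$ carries a canonical algebroid $\W_\stx$ of
formal deformation-quantization, linear over $\cor=\C((\hbar))$ \cite{Ko,P-S}.
A Lagrangian submanifold $L$ with a square root of its canonical bundle carries
a canonical simple module $\shc_L$ \cite{D-S}. Kashiwara and Schapira showed
that the complex of homomorphisms between two holonomic modules is perverse and
satisfies a Calabi-Yau duality, first for regular modules with smooth supports
\cite{K-S1} and then, in the formal setting, in general \cite{K-S2}. Holonomic
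$\W$-modules thus form a symplectic counterpart of perverse sheaves, in which
Lagrangian correspondences replace maps. It is natural to ask whether the
decomposition theorem \cite{BBD,Sa1} survives in this theory.

In this paper we show that it does. Let $L\subset\stx\times\sty$ and
$M\subset\sty$ be Lagrangian submanifolds such that
$p\colon Z=L\times_\sty M\to\stx$ is projective, and let $\shk$ be the transform
of $\shc_M$ by the kernel $\shc_L$. The main theorem
(Theorem~\ref{th:main}) states that a relatively ample class induces
isomorphisms $H^{-i}(\shk)\simeq H^i(\shk)$, that
$\shk\simeq\bigoplus_iH^i(\shk)[-i]$, and that \emph{the modules $H^i(\shk)$ are
semisimple} if $p(Z)$ is projective. Semisimplicity also holds in a conic
situation, which covers cotangent bundles of projective manifolds and conical
symplectic resolutions. On projective symplectic manifolds we obtain a class of
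semisimple holonomic modules with singular supports which is stable under
convolution and duality, and whose $\Ext$ groups satisfy the hard Lefschetz
theorem (\S~\ref{section:kernels}).

The closest earlier results concern the intersection of two smooth Lagrangians.
Brav, Bussi, Dupont, Joyce and Szendr\H{o}i \cite{BBDJS,Bu} glued sheaves of
vanishing cycles on such an intersection into a mixed Hodge module.
Gunningham and Safronov \cite{G-S}, extending \cite{S-S}, identified the
underlying perverse sheaf with the complex of Kashiwara and Schapira. Saito's
direct image theorem was applied to the vanishing cycles of a global function
in \cite{DMSS}. The hard Lefschetz part of our theorem is a rather short
consequence of these ideas. Hodge-theoretic questions on the modules $\shc_L$
are studied in \cite{Ml}, and Hodge structures on microlocal objects are
constructed for special symplectic manifolds in \cite{M-W,Ku-S}.

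The main point is semisimplicity, for which the classical arguments are not
available. There is no base manifold on which $\shk$ would be a Hodge module.
A simple $\W$-module may have a reducible support, and is not determined by its
restriction to the smooth locus. Moreover, the local system which describes
$H^i(\shk)$ on the smooth locus need not be semisimple
(Remark~\ref{rem:main}).

We proceed as follows. A submodule $\shn$ of $\shm=\bigoplus_iH^i(\shk)$ is split
by means of its determinant, an idea which goes back to Deligne \cite{De2}.
There is no exterior power of $\W$-modules. However, a local Lagrangian
fibration turns $\shm$ into a connection, of which $\det\shn$ spans a line in a
tensor power. Different fibrations give unrelated connections. We show that
their de Rham complexes can nevertheless be glued, along a generic curve in
$p(Z)$ mapped to $\PP^1$, into a single polarized object of Hodge theory on
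$\PP^1$. The hard Lefschetz theorem for this object gives a linear form which
does not vanish on $\det\shn$, hence a projector onto $\shn$ along the curve.
The projector extends to $\stx$ by the perversity theorem of \cite{K-S2}.

\section{$\W$-modules on a complex symplectic manifold}\label{section:W}

For a complex manifold $X$ we set $\sho_X^\hbar=\sho_X[[\hbar]][\hbar^{-1}]$.
If $\she$ is an $\sho^\hbar_X$-module with a flat connection $\nabla$, then
$\she e^{F/\hbar}$ denotes $\she$ with the connection $\nabla+dF/\hbar$.
De Rham complexes $\DR$ are placed in degrees $\leq0$, and $\cor_X[\dim X]$ is
perverse.

Let $\W_{T^*X}$ be the ring of formal deformation-quantization, twisted by
half-forms. (Untwisted, it is the ring $\widehat\W_{T^*X}$ of \cite{K-S1}, with
$\hbar=\tau^{-1}$.) The formal adjoint $*$ is an anti-involution with
$\hbar^*=-\hbar$. The operator $t=\hbar^2\partial_\hbar$ acts on $\W_{T^*X}$ as
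a derivation. A \emph{quantized transformation} above a symplectic isomorphism
is a filtered $\cor$-linear isomorphism of the rings $\W$ inducing it, extended
to $\W[t]$ by $t\mapsto t+A$ with $A\in\W(0)$, and commuting with $*$.
Quantized transformations exist locally. Two of them differ locally by a
translation of $t$ and by conjugation with an operator of principal symbol $1$.
The algebroid $\W_\stx$ is obtained by gluing along them \cite{P-S}.

An \emph{orientation} of a Lagrangian submanifold $L$ is a square root
$\Omega_L^{1/2}$ of its canonical bundle. The module $\shc_L$ of \cite{D-S}
(see also \cite{G-S}) is described in a chart as a simple module along $L$ with
the following data:
\begin{itemize}
\item a lattice $\shc_L(0)$ and an isomorphism
$\shc_L(0)/\hbar\shc_L(0)\simeq\Omega_L^{1/2}$, such that $\hbar^{-1}P$ acts as
the Lie derivative along the Hamiltonian field of $\sigma_0(P)$ whenever
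$P=P^*\in\W(0)$ and $\sigma_0(P)\vert_L=0$;
\item a compatible action of $t$ preserving the lattice, given locally and
modulo $\C+\C\hbar$.
\end{itemize}
Two such modules are related by a unique isomorphism. Indeed, the lattices are
locally isomorphic, the isomorphism is unique up to $\C[[\hbar]]^\times$, the
symbol fixes the constant term of this factor and $t$ fixes the other terms.
The data are transported by quantized transformations, so the local modules
glue. If $L\subset T^*X$ is the graph of $dF$, then
$\shc_L=\Omega_X^{1/2}\otimes\sho_X^\hbar e^{F/\hbar}$.

Let $\dim\stx=2n$. For a locally closed oriented Lagrangian submanifold $T$, set
\[
\shp_T(\shm)=\rhom_{\W_\stx}(\shc_T,\shm)[n].
\]

\begin{theorem}[{\cite[Th.~7.2.3]{K-S2}}]\label{th:KS}
Let $\shm$ and $\shn$ be holonomic $\W_\stx$-modules.
\bnum
\item The complex $\rhom_{\W_\stx}(\shm,\shn)[n]$ is $\C$-constructible and
perverse. In particular, $\shp_T$ is exact on holonomic modules.
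\item Composition induces an isomorphism
\[
\rhom_{\W_\stx}(\shm,\shc_T)\isoto\rhom_{\cor_T}(\shp_T(\shm),\cor_T[n]).
\]
\enum
\end{theorem}

We shall use finite projections, as in \cite{K-V}. Let $X$ and $B$ be open
subsets of affine spaces and let $\pi\colon T^*X\to X$ be the projection.
For holomorphic maps $\gamma\colon B\to X$ and $g\colon B\to\C$, set
\[
T(\gamma,g)=\{(x,b;\xi,\beta)\in T^*(X\times B);\
x=\gamma(b),\ \beta+\gamma^*\xi=dg\}.
\]
Its canonical module is generated by $\delta(x-\gamma(b))e^{g/\hbar}$.

\begin{lemma}\label{le:finite}
Let $\shm$ be a holonomic module on an open subset of $T^*X$ whose support is
finite over $X$, and set $\she(\shm)=\Omega_X^{-1/2}\otimes\pi_*\shm$.
\bnum
\item $\she(\shm)$ is a coherent $\sho_X^\hbar$-module with a flat connection,
and its stalks are projective. The functor $\she$ is exact, faithful and
compatible with external products.
\item The direct image on $B$ of $\shp_{T(\gamma,g)}(\shm\boxtimes\shc_B)$ is
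the de Rham complex of $\gamma^*\she(\shm)e^{-g/\hbar}$. This connection is of
the form $\she(\shm')$, with $\shm'$ holonomic on $T^*B$.
\enum
\end{lemma}
\begin{proof}
(i) Locally on $X$, the module $\shm$ has a lattice. Coherence of its direct
image and compatibility with products are checked modulo $\hbar$, by
\cite[Th.~1.6.4]{K-S2}. The Fitting ideals of $\she(\shm)$ are stable under
derivations. A non-zero ideal of $\sho^\hbar_{X,x}$ stable under derivations
contains a unit, since one can differentiate a non-zero element until its
leading coefficient in $\hbar$ is invertible. Hence the stalks are projective.

(ii) Use the Koszul resolution of $\shc_{T(\gamma,g)}$ given by the equations
of $T(\gamma,g)$. The module $\shm'$ is the convolution of $\shm$ with the dual
of $\shc_{T(\gamma,g)}$. It is coherent by \cite[Th.~3.2.1]{K-S2}, and its
support is finite over $B$.
\end{proof}

Taking for $B$ a point, we see that a holonomic module $\shm$ vanishes if
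$\shp_T(\shm)=0$ for all $T$.

\section{Hodge theory I}\label{section:hodge1}

We use graded-polarizable mixed Hodge modules on complex spaces, with rational
coefficients \cite{Sa1,Sa2}.

\begin{definition}
An \emph{HL-module} (for Hodge-Lefschetz) of center $w$ is a mixed Hodge module
$H$ with a nilpotent morphism $N\colon H\to H(-1)$ and a duality
$S\colon H\isoto\DD H(-w)$ such that $N$ is skew-adjoint, the weight filtration
is the monodromy filtration of $N$ centered at $w$, and $S(\cdot,N^k\cdot)$
polarizes the primitive part of $\gr^W_{w+k}H$ for $k\geq0$. We also allow
finite direct sums with different centers. A smooth HL-module is called an
\emph{HL-variation}. An \emph{HL-structure} on a perverse sheaf $Q$ over $\cor$
is an HL-module $H$ with an isomorphism $\cor\otimes_\Q H\simeq Q$.
\end{definition}

These are the strongly polarized objects of Saito, whose sign conventions we
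follow. HL-structures may be glued on open coverings and pulled back by
non-characteristic maps \cite[2.25--2.26]{Sa2}.

\begin{theorem}[{\cite[Prop.~5.3.5]{Sa1}, \cite[Th.~2.14]{Sa2}}]\label{th:saito}
Let $p$ be a projective morphism, $\ell$ a relatively ample class and $H$ an
HL-module of center $w$. For $i\geq0$, the morphism
$\ell^i\colon{}^{\rm p}H^{-i}(Rp_*H)\to{}^{\rm p}H^i(Rp_*H)(i)$ is an
isomorphism, and the $\ell$-primitive part of its source, endowed with $N$ and
$\pm S(\cdot,\ell^i\cdot)$, is an HL-module of center $w-i$.
\end{theorem}

By the Lefschetz decomposition, $\bigoplus_i{}^{\rm p}H^i(Rp_*H)$ is an
HL-module. This construction commutes with non-characteristic base change.

Let $\Delta$ be a disc and $\Delta^*=\Delta\setminus\{0\}$. By
\cite[Prop.~2.28, Th.~3.27]{Sa2}, a mixed Hodge module $H$ on $\Delta$, smooth on
$\Delta^*$, amounts to an admissible variation on $\Delta^*$, a mixed Hodge
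structure $\phi$, and morphisms $\can\colon\psi\to\phi$ and
$\var\colon\phi\to\psi(-1)$ with $\var\circ\can=N_\Delta$. Here $\psi$ is the
unipotent part of the limit mixed Hodge structure and $N_\Delta$ is the
normalized logarithm of the unipotent part of the monodromy. If $W'$ denotes the
weight filtration of $\phi$, the filtration induced by the weight filtration $W$
of $H$ is
\begin{equation}\label{eq:weight}
W_k\phi=\can(W_k\psi)+\bigl(W'_k\phi\cap\var^{-1}(W_k\psi)\bigr).
\end{equation}
This follows by induction on $k$ from the fact that $\gr^W_kH$ is the direct sum
of an intermediate extension and of the punctual module
$\ker(\var\vert\gr_k^W\phi)$, which is pure of weight $k$.

\begin{lemma}\label{le:glue}
Let $H$ be an HL-module on $\Delta$, smooth on $\Delta^*$. Let $H'$ be an
admissible HL-variation on $\Delta^*$ which differs from $H\vert_{\Delta^*}$
only by its Hodge filtration, and has the same limit Hodge filtration.
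Then $H'$ extends to an HL-module with the same perverse sheaf, $N$ and $S$
as $H$.
\end{lemma}
\begin{proof}
Glue $H'$ to the data $(\phi,\can,\var)$ of $H$. Then $N$ and $S$ are still
morphisms of gluing data. By \eqref{eq:weight}, the weight filtration is
unchanged, and so are the punctual summands of $\gr^W$ with their Hodge
structures and pairings. The other summands are orthogonal to these. They are
intermediate extensions, and their primitive parts are polarized because they
are so on $\Delta^*$ \cite[Th.~3.21]{Sa2}.
\end{proof}

The next lemma is needed only in the conic case.

\begin{lemma}\label{le:cap}
Let $H$ be an admissible HL-variation on $\Delta^*$. Assume that the monodromy
filtration of $N+\epsilon N_\Delta$ is independent of $\epsilon\geq0$. Then the
intermediate extension of $H$ is an HL-module.
\end{lemma}
\begin{proof}
We have $N_\Delta W_k\subset W_{k-2}$. Hence $\gr^WH$ has finite monodromy, the
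weight filtration of $\psi$ is $W$ up to the usual shift, and $N$ polarizes
$\psi$. By continuity, $N+\epsilon N_\Delta$ polarizes $\psi$ for all
$\epsilon\geq-\epsilon_0$, where $\epsilon_0>0$ is small. Thus
$N-\epsilon_0N_\Delta$ and $N_\Delta$ generate a nilpotent orbit, and $N$ is
interior to its cone. For the intermediate extension,
$\phi=\operatorname{Im}N_\Delta$ with the pairing
$(N_\Delta u,N_\Delta v)\mapsto S(u,N_\Delta v)$. By the descent lemma
\cite[(1.16)]{CKS}, $N$ polarizes $\phi$, whose center is that of $H$. Finally,
\eqref{eq:weight} gives $W_k\phi=W'_k\phi$, so the punctual summand in weight $k$
is $\gr^{W'}_k\phi$.
\end{proof}

\section{Hodge theory II}\label{section:hodge2}

Let $F$ be a holomorphic function on $X$ and let $\phi_F$ be the vanishing cycle
functor, shifted so as to be exact. The next result is essentially in
\cite{S-S,G-S}. We include a proof because we rely on its functoriality.

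\begin{proposition}\label{pro:compare}
Let $A$ be a mixed Hodge module on $X$, with underlying left $\shd$-module
$\sha$. On $F^{-1}(0)$ there is an isomorphism
\[
\cor\otimes_\Q\phi_F(A)\simeq\DR(\sha\otimes_{\sho}\sho_X^\hbar e^{F/\hbar}),
\]
functorial in $A$ and for isomorphisms of $(X,F)$. Up to constants depending
only on dimensions, it is compatible with direct image by closed embeddings and
with inverse image by projections.
\end{proposition}
\begin{proof}
Let $\shb=(\DD\sha)[\partial_t]e^{-F\partial_t}$ be the direct image of $\DD\sha$
by the graph of $F$. Let $V^\bullet$ be its Kashiwara-Malgrange filtration,
indexed so that $\theta-\alpha$ is nilpotent on $\gr_V^\alpha$, where
$\theta=\partial_tt$. By regularity, each $V^\alpha$ is $\shd_X$-coherent. Set
$\Phi=V^0/V^1$ and
\[
\shb_0=\operatorname{Coker}\bigl(1-\hbar\partial_t\colon V^1[\hbar]\to V^0[\hbar]\bigr).
\]
This coherent $\shd_X[\hbar]$-module has no $\hbar$-torsion, and
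$\shb_0/\hbar\shb_0=\Phi$. Since
$\partial_t\colon\gr_V^{\alpha+1}\to\gr_V^\alpha$ is bijective for $\alpha<0$,
we have $\shb_0[\hbar^{-1}]=(\DD\sha)[\hbar^{\pm1}]e^{-F/\hbar}$.

The operator $\theta$ acts on $\shb_0$ with $\theta\hbar=\hbar(\theta+1)$. Its
eigenvalues on $\hbar^j\shb_0/\hbar^{j+1}\shb_0$ lie in $[j,j+1)$. The generalized
eigenspaces therefore identify the $\hbar$-adic completions of $\shb_0$ and of
$\Phi[\hbar]$. Hence (see \cite{DGS} for $\shd_X[[\hbar]]$-modules)
\[
\rhom_{\shd[\hbar]}(\shb_0,\sho[[\hbar]])\simeq\rhom_\shd(\Phi,\sho[[\hbar]])
\simeq\C[[\hbar]]\otimes\rhom_\shd(\Phi,\sho).
\]
Invert $\hbar$ and shift by $\dim X$. The left side becomes the de Rham complex
of the statement. The right side becomes
$\cor\otimes\DD\phi_F\DD A\simeq\cor\otimes\phi_FA$. Each step has the asserted
compatibilities.
\end{proof}

Set $\shp_F=\DR(\sho_X^\hbar e^{F/\hbar})$. It is supported by the critical locus
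of $F$, on which we may locally assume $F=0$. With its monodromy and its
duality, $\phi_F(\Q_X[\dim X])$ is an HL-module \cite[\S~5.2]{Sa1}. Its unipotent
part has center $\dim X$ and the other part has center $\dim X-1$. Thus $\shp_F$
has an HL-structure.

An isomorphism of perverse sheaves with HL-structures is a \emph{similitude} if,
after multiplication by a constant in $\cor^\times$ and a Tate twist, it comes
from an isomorphism of mixed Hodge modules which commutes with $N$ and multiplies
$S$ by a constant. In this section the constants depend only on dimensions. Since
$-1$ is an automorphism of every HL-module, signs play no role.

\begin{lemma}\label{le:basechange}
Let $F$ be a function on $B\times Y$ such that, locally,
$\vert d_BF\vert\leq C\vert d_YF\vert$. Then the microsupport of $\shp_F$ contains
no non-zero covector coming from $B$. For any map $\gamma\colon B'\to B$ of
manifolds, the pull-back of forms
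\[
\gamma^{-1}\shp_F[\dim B'-\dim B]\to\shp_{\gamma^*F}
\]
is a similitude.
\end{lemma}
\begin{proof}
The microsupport consists of limits of multiples of $dF$, by the normal cone
estimate of \cite{K-S1} and \cite[Ch.~7]{K-S2}. This gives the first assertion.

Factoring $\gamma$ through its graph, we may assume that $B'=\{b_1=0\}$ is a
smooth hypersurface. Let $j$ be the inclusion of its complement and omit shifts.
For a constructible complex $A$ pulled back from $B$, there is a natural morphism
\[
\mu_A\colon\phi_F(\Q)\otimes A\to\phi_F(A).
\]
The vector field
$\partial_{b_1}-(\partial_{b_1}F)\vert d_YF\vert^{-2}
\sum_i\overline{\partial_{y_i}F}\,\partial_{y_i}$
is smooth and bounded on $\{F\neq0\}$, and it annihilates $F$. Its flow moves a
small neighborhood of a point of $\{b_1=F=0\}$, deprived of $F^{-1}(0)$, into
$\{b_1=0\}$. It does so inside a slightly larger neighborhood, preserving $F$ and
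fixing $\{b_1=0\}$. Hence $\mu_A$ is an isomorphism for $A=\Q_{B'\times Y}$.
It is then an isomorphism for $A=j_!\Q$ and $A=Rj_*\Q$.

For these two objects, the source of $\mu_A$ is respectively the $!$-extension and
the $*$-extension of $j^{-1}\phi_F(\Q)$, by the first assertion. Outside $B'$,
$\mu_A$ is the identity. By adjunction, the two isomorphisms are morphisms of mixed
Hodge modules, commute with $N$, and respect the pairing between the $!$-extension
and the $*$-extension. Passing to the kernel of $j_!\Q\to\Q$ and to the cokernel of
$\Q\to Rj_*\Q$, in the perverse sense, we get the same properties for
$A=\Q_{B'\times Y}$.

Finally, the restriction morphism $\Q\to\Q_{B'\times Y}$ is the connecting morphism
of the first of these short exact sequences. On de Rham complexes it induces the
restriction of forms. We conclude by Proposition~\ref{pro:compare}.
\end{proof}

\begin{lemma}\label{le:stab}
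The external product $\shp_F\boxtimes\shp_{uv}\to\shp_{F+uv}$ on $X\times\C^2$ is a
similitude. Here $\shp_{uv}$ is one-dimensional and supported at the origin.
\end{lemma}
\begin{proof}
For $A$ perverse on $\C^2$, consider the Thom-Sebastiani isomorphism \cite{Ma}
\[
\phi_F(\Q)\boxtimes\phi_{uv}(A)\isoto\phi_{F+uv}(\Q\boxtimes A),
\]
which is functorial in $A$. Let $A_!$ and $A_*$ be the two extensions of the
constant perverse sheaf on $\{u\neq0\}$. The Milnor fiber of $uv$ has the
cohomology of $\{u\neq0\}$, so $\phi_{uv}(A_*)$ has zero stalk at the origin. It is
thus the $!$-extension of its restriction to $\{v\neq0\}$. Dually, $\phi_{uv}(A_!)$
is a $*$-extension.

On $\{v\neq0\}$ one may replace $A_!$ and $A_*$ by the constant sheaf on $\{u=0\}$,
and the isomorphism is then that of inverse image by a projection. By adjunction,
the isomorphisms for $A_!$ and $A_*$ respect the Hodge structures, $N$ and the
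pairing, and they agree with the external product of de Rham complexes. These
properties pass to $\Q[2]$, which is a quotient of $A_!$ and a subobject of $A_*$.
\end{proof}

Let $T$ and $L$ be oriented Lagrangian submanifolds of $\stx$. Near a point of
$T\cap L$, a Lagrangian foliation transversal to both identifies $\stx$ with an open
subset of $T^*T$, and $L$ with the graph of some $dF$. It gives an isomorphism
\begin{equation}\label{eq:chart}
\shp_T(\shc_L)\simeq\shp_F.
\end{equation}
By \S~\ref{section:W}, this isomorphism is determined by the foliation up to a sign,
the choice of an isomorphism between the orientations of $L$ and $T$. The following
theorem combines results of \cite{BBDJS,Bu,G-S}. We prove it directly, since we need
it for every foliation.

\begin{theorem}\label{th:structure}
There is a unique HL-structure on $\shp_T(\shc_L)$ for which all the isomorphisms
\eqref{eq:chart} are isomorphisms of HL-structures.
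\end{theorem}
\begin{proof}
We must show that two foliations define the same structure near a point
$z\in T\cap L$. Use the first one to identify $\stx$ with $T^*T$. The second one
corresponds to a symplectic transformation fixing $T$ pointwise, with generating
function $\langle x,\xi'\rangle+h(x,\xi')$, where $h$ vanishes to second order on
$\xi'=0$. On the line of functions $sh$, $s\in\C$, transversality to $L$ at $z$ fails
for finitely many $s$. It is thus enough to treat a holomorphic family $\varphi_s$ of
such transformations, with $s$ in a small disc $\Delta$ and $\varphi_0={\rm id}$. Its
Hamiltonian $h_s$ vanishes to second order on $T$.

Let $\tilde\varphi$ be the flow on $T^*(T\times\Delta)$ of the Hamiltonian $sh_{rs}$
for $0\leq r\leq1$. It fixes the zero-section and sends $L\times\Delta$ to the graph of
$dF$, where $F=F(x,s)$ satisfies $\partial_sF=\pm h_s(x,\partial_xF)$. Solving the
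Heisenberg equation for the Weyl quantization of this Hamiltonian, order by order in
$\hbar$, we get a quantized transformation above $\tilde\varphi$. It gives an
isomorphism
\[
\iota\colon\shp_T(\shc_L)\boxtimes\cor_\Delta[1]\isoto\shp_F.
\]
This transformation fixes $s$, and induces for each $s_0$ a quantized transformation
above $\varphi_{s_0}$. Reduction of the canonical modules modulo $s-s_0$ respects
symbols and the action of $t$. Therefore $\iota$ restricts at $s$ to the isomorphism
$\iota_s\colon\shp_T(\shc_L)\isoto\shp_{F_s}$ attached to $\varphi_s$.

Write $\partial_sF=\sum a_i\partial_{x_i}F$, with $a_i$ in the ideal $(\partial_xF)$. The
flow of $\partial_s-\sum a_i\partial_{x_i}$ transforms $F$ into $F_0$ and is the identity
on the critical locus. It gives an isomorphism
$\shp_F\simeq\shp_{F_0}\boxtimes\cor_\Delta[1]$ whose restrictions
$\chi_s\colon\shp_{F_s}\to\shp_{F_0}$ are isomorphisms of HL-structures. A morphism
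between perverse sheaves pulled back from $T$ is constant along $\Delta$. Hence
$\chi_s\iota_s=\iota_0$.
\end{proof}

\begin{lemma}\label{le:conormal}
Let $X=X'\times\C^c$ with $c$ even. Let $L$ be the graph of $dF$, and let $T$ be the
product of the graph of $dg$ in $T^*X'$ with $T^*_0\C^c$. Then the natural isomorphism
$\shp_T(\shc_L)\simeq\shp_{F(\cdot,0)-g}$ is a similitude.
\end{lemma}
\begin{proof}
Conjugating by $e^{g/\hbar}$, we may assume $g=0$. Conjugation by
$e^{(F-F(\cdot,0))/\hbar}$ fixes $\shc_T$ and its generator, so we may also assume that
$F$ is a function on $X'$. The pair $(T,L)$ is now the product of a pair in $T^*X'$ with a
fixed pair of transversal Lagrangian subspaces of $\C^{2c}$. The latter is linearly
isomorphic to the zero-section and the graph of $d(\sum_{i\leq c/2}u_iv_i)$. Apply
Theorem~\ref{th:structure} to the product foliation, and then Lemma~\ref{le:stab}.
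\end{proof}

\section{Statement of the main theorem}\label{section:main}

Let $\stx$ and $\sty$ be complex symplectic manifolds of dimensions $2n$ and $2n'$. A
\emph{datum} on $\stx$ is a pair of closed oriented Lagrangian submanifolds
$L\subset\stx\times\sty$ and $M\subset\sty$ such that
\[
p\colon Z=L\cap(\stx\times M)\to\stx
\]
is projective. We fix a relatively ample class $\ell$ on $Z$ and set
\[
\shk=Rp_*\rhom_{\W_\sty}(\shc_M,\shc_L)[n'].
\]
This complex is coherent by \cite[Th.~3.2.1]{K-S2}. It is holonomic, since $p(Z)$ is
isotropic.

\begin{definition}\label{def:conic}
The datum is \emph{conic} if the following conditions hold.
\begin{enumerate}[{\rm(a)}]
\item The group $\C^\times$ acts on $\stx$ and $\sty$, preserves $L$ and $M$, and
$\rho\in\C^\times$ multiplies both symplectic forms by $\rho^w$, with $w>0$.
\item For some closed invariant analytic subset $K\subset p(Z)$, the action on
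$(p(Z)\times\C)\setminus(K\times\{0\})$, of weight one on $\C$, is proper and the quotient
is projective.
\end{enumerate}
\end{definition}

Condition (b) follows from (a) when $\stx$ is the cotangent bundle of a projective manifold
or a conical symplectic resolution. One takes for $K$ the set of points with bounded orbit.

\begin{theorem}\label{th:main}
Consider a datum on $\stx$.
\bnum
\item For $i\geq0$, the morphism $\ell^i\colon H^{-i}(\shk)\to H^i(\shk)$ is an isomorphism.
\item There is an isomorphism $\shk\simeq\bigoplus_iH^i(\shk)[-i]$.
\item Assume that $p(Z)$ is a projective variety, or that the datum is conic. Then each
$H^i(\shk)$ is a finite direct sum of irreducible holonomic $\W_\stx$-modules.
\enum
\end{theorem}

Part (iii) is proved in \S~\ref{section:proof}.

\begin{proof}[Proof of {\rm(i)} and {\rm(ii)}]
For an oriented Lagrangian $T\subset\stx$, adjunction gives
\begin{equation}\label{eq:adj}
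\shp_T(\shk)\simeq Rp_*\shp_{T\times M}(\shc_L),
\end{equation}
compatibly with $\ell$. By Theorem~\ref{th:KS}, the $i$-th perverse cohomology of the left
side is $\shp_T(H^i(\shk))$. By Theorems~\ref{th:structure} and~\ref{th:saito}, the kernel and
the cokernel of $\ell^i$ are annihilated by all the functors $\shp_T$. Hence they vanish.
Part (ii) follows from (i) by Deligne's criterion \cite{De1}.
\end{proof}

\begin{remark}\label{rem:main}
(i) Orientations are only ever compared up to sign. The statements and proofs are therefore
unchanged if $\W_\stx$ and $\W_\sty$ are twisted by $\{\pm1\}$-gerbes, and the orientations
are twisted accordingly. With this convention, a morphism $h\colon Y\to X$ of projective
manifolds defines a conic datum: $L$ is the conormal bundle to the graph and $M$ is the
zero-section. Then $\shk$ is the $\W$-module associated with the direct image of $\sho_Y$, and
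Theorem~\ref{th:main} takes the form of the classical decomposition theorem.

(ii) A global hypothesis is necessary in (iii). In the preceding example, let $X$ be a curve and
assume that the monodromy on the vanishing cohomology at some critical value is not semisimple.
Outside the zero-section, some $H^i(\shk)$ is given along the corresponding cotangent fiber by a
local system which is not semisimple.
\end{remark}

\section{Families of Lagrangian submanifolds}\label{section:families}

We fix a datum and set $\shm=\bigoplus_iH^i(\shk)$. By \eqref{eq:adj} and
Theorem~\ref{th:saito}, each $\shp_T(\shm)$ has a natural HL-structure.

Let $\Lambda$ be the union of the $n$-dimensional components of $p(Z)$. It contains the support
of $\shm$. Let $I$ and $J$ be the ideals of $\sho_L$ generated by the ideals of $M$ and of
$p(Z)$, respectively. Let $\Lambda^\circ$ be the set of points of $\Lambda$ at which $p(Z)$ is
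smooth and above which $J$ is contained in the integral closure of $I$. Since $p$ is proper,
$\Sigma=\Lambda\setminus\Lambda^\circ$ is analytic. The first assertion below is a Bertini
theorem in the style of Teissier.

\begin{lemma}\label{le:good}
\bnum
\item $\Lambda^\circ$ is dense in $\Lambda$.
\item Let $z\in Z$ lie above $\Lambda^\circ$, and let $(x;\xi)$ be symplectic coordinates near
$p(z)$ in which $\Lambda$ is the graph of $dg$. There are symplectic coordinates $(y;\eta)$ on
$\sty$ such that, near $z$, $M=\{\eta=0\}$ and $L$ is the graph of $dF(x,y)$, with
$\vert d_x(F-g)\vert\leq C\vert d_yF\vert$.
\enum
\end{lemma}
\begin{proof}
(i) We may discard the components of $L$ on which $I=0$, since $J=0$ there. Let $E$ be a component
of the divisor of $I$ in the normalized blow-up of $I$, with multiplicity $e$. Assume that its
image in $\stx$ has dimension $n$. We must show that $J$ has order $\geq e$ along $E$.

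Near a general point of $E$, choose symplectic coordinates with $p(Z)=\{\xi=0\}$ and
$M=\{\eta=0\}$. Choose coordinates on the blow-up which include $x_1,\dots,x_n$ and an equation $u$
of $E$. The closed form $\xi\,dx+\eta\,dy$ equals $dG$, with $G\vert_E=0$. Since
$\partial_uG=\eta\,\partial_uy$, the function $G$ has order $\geq e+1$. Hence
$\xi_i=\partial_{x_i}G-\eta\,\partial_{x_i}y$ has order $\geq e$.

(ii) On $L$, the distance to $\Lambda$ is bounded by a multiple of the distance to $M$. So $T_zL$
contains no non-zero vector $(u,0)$ with $u$ tangent to a fiber of $x$. Choose the fibers of $y$
transversal to $M$ and to the Lagrangian subspace obtained by reducing $T_zL$ along $dx=0$. Then $L$
is a graph over $(x,y)$, and the inequality is the bound just mentioned.
\end{proof}

Orientations of $\Lambda^\circ$ exist locally. They define $V=\shp_{\Lambda^\circ}(\shm)[-n]$ locally
and up to sign, so that $\send(V)$ is globally defined. In a chart in which $\Lambda^\circ$ is
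unramified over the $x$-space, we use the orientation $\sqrt{dx}$. On the sheet $\xi=dg_a$, the sheaf
$V$ is then the sheaf of flat sections of $\she(\shm)e^{-g_a/\hbar}$.

\begin{lemma}\label{le:regular}
$V$ is a local system underlying an HL-variation, and $\shm\simeq V\otimes\shc_{\Lambda^\circ}$ along
$\Lambda^\circ$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{le:good} and~\ref{le:basechange}, $\shp_{\Lambda^\circ\times M}(\shc_L)$ is
non-characteristic for the projection to $\Lambda^\circ$. Its proper direct image is therefore locally
constant. The same lemmas, applied to the inclusion of a point, show that the stalk of $V$ maps
isomorphically to the fiber of $\she(\shm)$. We conclude by Lemma~\ref{le:finite}.
\end{proof}

\begin{proposition}\label{pro:family}
Assume that $n$ is even. Consider a chart in which $p(Z)$ is finite over the $x$-space $X$, and maps
$\gamma\colon B\to X$ and $g\colon B\to\C$. Then
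\[
Q=\DR\bigl(\gamma^*\she(\shm)e^{-g/\hbar}\bigr)
\]
has an HL-structure with the following property. Let $B^\circ\subset B$ be an open set such that
$p(Z)$ is unramified and contained in $\Lambda^\circ$ above $\gamma(B^\circ)$. Denote the local sheets
by $\xi=dg_a$ and the local lifts of $\gamma$ by $\gamma_a$. Assume that each $d(\gamma^*g_a-g)$
vanishes either identically or nowhere. Then the natural isomorphism
\[
\textstyle\bigoplus_a\gamma_a^{-1}V[\dim B]\isoto Q\vert_{B^\circ},
\]
where $a$ ranges over the sheets of the first kind, is a similitude.
\end{proposition}
\begin{proof}
The datum $(L\times B,M)$ on $\stx\times T^*B$ gives the module $\shm\boxtimes\shc_B$. We set
$T=T(\gamma,g)$ and obtain the structure on $Q$ from Lemma~\ref{le:finite}~(ii).

Above $B^\circ$, the intersection $(T\times M)\cap(L\times B)$ is the disjoint union of the pull-backs
of $Z$ by the $\gamma_a$ of the first kind. Pull-back of forms in the variables $x$, with coefficients
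in $\rhom_{\W_\sty}(\shc_M,\shc_L)$, defines on each of them a morphism
\[
\gamma_a^{-1}\shp_{\Lambda^\circ\times M}(\shc_L)[\dim B-n]\to\shp_{T\times M}(\shc_{L\times B}).
\]
Its direct image induces the morphism of the statement. In the coordinates of
Lemma~\ref{le:good}~(ii), it is the morphism of Lemma~\ref{le:basechange} for $F-g_a$, followed by the
isomorphism of Lemma~\ref{le:conormal} for the $n$ normal variables $x-\gamma(b)$. It is thus a
similitude, with constants independent of the point and of $a$. So is its direct image.
\end{proof}

The $m$-th power $(L^m,M^m)$ is a datum on $\stx^m$. By the K\"unneth formula, a case of the
associativity of convolution \cite[\S~3.2]{K-S2}, it gives the module $\shm^{\boxtimes m}$. The results
above apply to it on $(\Lambda^\circ)^m$. They give an HL-variation $V^{(m)}$ whose underlying local
system is $V^{\boxtimes m}$. We shall not need to compare its Hodge structure with that of $V$.

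\begin{lemma}\label{le:conic}
Assume that the datum is conic. Let $U_1,\dots,U_m$ be small balls in $\Lambda^\circ$. The inverse image
of $V^{(m)}$ by
\[
\textstyle\prod_iU_i\times(\C^\times)^m\to(\Lambda^\circ)^m,\qquad(u,b)\mapsto(b_i^{-1}\cdot u_i)_i
\]
is admissible along $b_1\cdots b_m=0$. If $wN_i$ is the normalized logarithm of the unipotent part of its
monodromy around $b_i=0$, then $N=\sum_iN_i$.
\end{lemma}
\begin{proof}
Set $T=\Lambda^\circ\times M$. Choose coordinates $(x;\xi)$ on $\stx\times\sty$ near a point of $T\cap L$,
in which $T$ is the zero-section and $L$ is the graph of $dF$. The Liouville form $\alpha$ of the action
vanishes on $T$ and $L$. So $\xi\,dx=\alpha+d\Theta$, with $\Theta\vert_T=0$ and $\Theta\vert_L=F$. The map
\[
(x,\rho;\xi,\sigma)\mapsto\bigl(\rho\cdot(x;\rho^{-w}\xi),\
(\rho;\sigma-w\rho^{w-1}\Theta(x;\rho^{-w}\xi))\bigr)
\]
to $\stx\times\sty\times T^*\C^\times$ pulls the Liouville form back to
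$\xi\,dx+\sigma\,d\rho-d(\rho^w\Theta)$. It is thus a symplectic chart. In it, $T\times\C^\times$ is the
zero-section and $L\times\C^\times$ is the graph of $d(\rho^wF)$.

Apply Theorem~\ref{th:structure} to a product of such charts. Up to a local system of order two, the
inverse image of $\shp_{T^m}(\shc_{L^m})$ by the action is, locally on $Z^m$, the HL-module $\shp_G$ with
$G=\sum_ib_i^{-w}F_i$. Since $G$ is meromorphic, the constant Hodge module on its graph extends across
$b_1\cdots b_m=0$, and so do its vanishing cycles. The local $*$-extensions are canonical and glue
\cite[2.11]{Sa2}. Their direct image extends the variation, which is therefore admissible
\cite[Th.~3.27]{Sa2}.

Multiplying all the $b_i$ by $e^{i\vartheta}$ moves the Milnor fiber $\{G=t\}$ in the same way as
multiplying $t$ by $e^{iw\vartheta}$. This gives the last assertion.
\end{proof}

\section{Adapted charts}\label{section:charts}

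We assume $n\geq1$ and write $x=(x_1,y)$, with $y=(x_2,\dots,x_n)$.

\begin{definition}
A symplectic chart $(x;\xi)$ centered at $s\in\Lambda$ is \emph{adapted} if, near $s$, the set $p(Z)$ equals
$\Lambda$, is finite over the $x$-space, and is unramified and contained in $\Lambda^\circ$ over
$\{x_1\neq0\}$. The line $\{y=0\}$ is the \emph{axis} of the chart.
\end{definition}

The normalization of each branch of $\Lambda$ at $s$ is then a polydisc with coordinates $(z,y)$, where
$x_1=z^e$. On it, $\xi\,dx$ is the differential of a holomorphic function vanishing at the origin. We denote
by $g_a$ the determinations of these functions on the various sheets $a$.

\begin{lemma}\label{le:charts}
There is a countable union $\Sigma'\subset\Sigma$ of locally closed analytic sets of dimension $\leq n-2$
such that each $s\in\Sigma\setminus\Sigma'$ has an adapted chart, with $\Sigma=\Lambda\cap\{x_1=0\}$,
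satisfying the following conditions.
\begin{enumerate}[{\rm(a)}]
\item If the integers $n_a$ are not all zero and $\sum n_a=0$, then $\sum n_ag_a$ is not constant on the axis.
\item Let $P$ be a section of $\send(V)$ over $\{x_1\neq0\}$, regarded as a flat endomorphism of $\she(\shm)$.
If the restriction of $P$ to the axis extends across $x_1=0$, then $P$ extends to an endomorphism of $\shm$
near $s$.
\end{enumerate}
\end{lemma}
\begin{proof}
We put in $\Sigma'$ the components of $\Sigma$ of dimension $\leq n-2$, and the intersection of $\Lambda$ with
the other components of $p(Z)$. The problem is local near a point $s_0\in\Sigma$.

(1) The symplectic group is transitive on lines. Hence a general Lagrangian subspace meets the tangent cone of
$\Lambda$ at $s_0$ only at $0$. So there is a chart in which $\Lambda$ is finite over a polydisc. Let $x^0$ be a
point near the center over which $\Lambda$ is unramified, with fiber $\{\xi_a\}$. Choose a polynomial $h(\xi)$
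such that the numbers $h(\xi_a)$ are linearly independent over $\Q$. The flow of $(x_1-x_1^0)h(\xi)$ preserves
$\{x=x^0\}$, and moves the first coordinate of $\xi_a$ with velocity $\pm h(\xi_a)$. Compose the chart with this
flow, for a small and very general time. Then $\Lambda$ is still finite over a polydisc, and the $\xi_a$ are
independent over $\Q$. By analytic continuation, the forms $dg_a$ are independent over $\Q$ near every
unramified point.

Let $D$ be a hypersurface containing the branch locus and the image of $\Sigma$. Outside a subset of dimension
$\leq n-2$, the hypersurface $D$ is smooth and $\Lambda\cap x^{-1}(D)\to D$ is a local homeomorphism. Near a
remaining point of $\Sigma$, change the coordinates $x$ so that $D=\{x_1=0\}$. We obtain an adapted chart over a
polydisc $\Delta\times\Delta'$. It stays adapted when centered at the point above any $(0,y^0)$.

(2) Let $G=\sum n_ag_a$, with $n_a$ as in (a). All the sheets meet above $D$, so the coefficients of $dG$ tend to
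$0$ with $x_1$. Since $dG\neq0$, we get $\partial_{x_1}G\neq0$. Hence (a) holds for $y^0$ outside a countable union
of proper analytic subsets.

(3) Shrinking the polydisc, we may regard $\send(\she(\shm))$ as a direct summand of a free $\sho^\hbar$-module.
The sections $P$ in (b) form a finite-dimensional space over $\cor$. The coefficients of the negative powers of
$x_1$ in $P$ form a sequence $\operatorname{pol}(P)$ of elements of the integral domain $A=\sho(\Delta')((\hbar))$.
Let $P_1,\dots,P_k$ be a basis of a complement to the kernel of $\operatorname{pol}$.

Suppose that $\sum a_i\operatorname{pol}(P_i)=0$ with $a_i\in A$. Then $\sum a_iP_i$ is holomorphic across $x_1=0$,
and so are its covariant derivatives $\sum(\partial_ya_i)P_i$. The space of relations over the fraction field of $A$
is thus stable under $\partial_y$. Its reduced echelon basis has entries in the field of constants $\cor$, so this
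space is zero. Hence some $k\times k$ minor of the $\operatorname{pol}(P_i)$ is non-zero in $A$.

For $y^0$ outside a proper analytic subset, $\operatorname{pol}(P)(y^0)=0$ therefore implies $\operatorname{pol}(P)=0$,
that is, $P$ preserves $\she(\shm)$. The resulting endomorphism of $\shm$ is $\W$-linear, because it is so on
$\Lambda^\circ$ and $\shm$ has no section supported by $\Sigma$.
\end{proof}

\begin{lemma}\label{le:extend}
Let $P$ be an endomorphism of $\shm$ on $\Lambda^\circ$. Assume that it extends near at least one point of each
$(n-1)$-dimensional component of $\Sigma$. Then it extends to $\Lambda$.
\end{lemma}
\begin{proof}
Set $F=\rhom_{\W_\stx}(\shm,\shm)$. The obstruction to extending $P$ is a section of $H^1_\Sigma(F)$. By
Theorem~\ref{th:KS}, this sheaf is locally constant outside an analytic set $\Sigma_2\subset\Sigma$ of dimension
$\leq n-2$. Each component of $\Sigma$ stays connected when $\Sigma_2$ is removed. So $P$ extends to
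$\Lambda\setminus\Sigma_2$. Since $F[n]$ is perverse, $H^j_{\Sigma_2}(F)=0$ for $j\leq1$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}~(iii)}\label{section:proof}

We may assume $n\geq1$. Since $\Lambda$ has finitely many components, $\shm$ has finite length. It is enough to
show that a non-zero coherent submodule $\shn\subset\shm$ is a direct summand. By Lemma~\ref{le:regular},
$\shn=V'\otimes\shc_{\Lambda^\circ}$ on $\Lambda^\circ$ for a local subsystem $V'\subset V$. Denote by $r(c)$ the rank
of $V'$ at $c$.

\medskip\noindent
(a) \emph{The curve.}
Set $\overline\Lambda=\Lambda$ in the projective case. In the conic case, let $\overline\Lambda$ be the closure of
$\Lambda\simeq\Lambda\times\{1\}$ in the quotient of Definition~\ref{def:conic}. Since $\Sigma$ is then invariant,
$\overline\Sigma\setminus\Sigma$ has dimension $\leq n-2$.

Let $C\subset\overline\Lambda$ be the intersection of $n-1$ very general hyperplane sections, and let $\tilde C$ be its
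inverse image in the normalization. Then $C$ avoids $\Sigma'$ and $\overline\Sigma\setminus\Sigma$, and meets each
$(n-1)$-dimensional component of $\Sigma$. By Bertini's theorem, $\tilde C$ is smooth and transversal to the inverse
image of $\Sigma$. By the Lefschetz theorem for $\pi_0$ and $\pi_1$ \cite[II, \S~1.2]{G-M},
\begin{equation}\label{eq:lef}
\Gamma(\Lambda^\circ;\send(V))\isoto\Gamma(C\cap\Lambda^\circ;\send(V)).
\end{equation}

For each $s\in C\cap\Sigma$, fix a chart as in Lemma~\ref{le:charts} and a number $\beta_s\in\C$, these numbers being
distinct. On each branch $x_1=z^e$ at $s$, the function $z$ is a coordinate on $\tilde C$. By the Riemann-Roch theorem,
there is a finite morphism $f\colon\tilde C\to\PP^1$ such that
\begin{equation}\label{eq:jet}
f=\beta_s+z^e+O(z^{e+1})
\end{equation}
on all these branches, and such that $f=\infty$ at the points above $\overline\Lambda\setminus\Lambda$. Let
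$R\subset\PP^1$ consist of $\infty$, the $\beta_s$ and the critical values of $f$.

\medskip\noindent
(b) \emph{A variation on $\PP^1\setminus R$.}
Set $r=\sum_{c\in f^{-1}(\beta)}r(c)$ for $\beta\notin R$, and $m=2r$. Consider the sequences $(c_1,\dots,c_m)$ in a
fiber of $f$ in which each point $c$ occurs exactly $2r(c)$ times. They form a finite covering of $\PP^1\setminus R$,
mapped to $(\Lambda^\circ)^m$. Let $D$ be the direct image of the pull-back of $V^{(m)}$. Thus
\[
D_\beta=\bigoplus V_{c_1}\otimes\dots\otimes V_{c_m}\subset
\Bigl(\bigoplus_{c\in f^{-1}(\beta)}V_c\Bigr)^{\otimes m}.
\]
We use one orientation near each $c$. Its sign ambiguity occurs an even number of times, so $D$ is a well-defined
HL-variation. We shall extend it to an HL-module on $\PP^1$.

\medskip\noindent
(c) \emph{Extension at finite distance.}
Let $\beta_0\in R$, with $\beta_0\neq\infty$ in the conic case. Let $\Delta$ be a small disc around $\beta_0$, with
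coordinate $x_1=\beta-\beta_0$ (or $1/\beta$). Let $s_1,\dots,s_k$ be the points of $\Lambda$ below $f^{-1}(\beta_0)$. At
most one of them lies in $\Sigma$, and it already has a chart.

At any other $s_j$, choose coordinates $(z,y)$ on $\Lambda$ such that $C=\{y=0\}$ and $f$ is given by $x_1=z^e$. By the
Darboux-Weinstein theorem, there is an adapted chart in which $\Lambda$ is parametrized by
\[
x=(z^e,y),\qquad\xi=(\lambda_1z+\dots+\lambda_ez^e,0,\dots,0).
\]
Here $\lambda_1\neq0$, and the $\lambda_i$ are otherwise arbitrary. We choose them very general, and identify all the axes
with $\Delta$. Let $(n_a)$ be a non-zero family of integers, indexed by the sheets of all these charts, whose sum over each
chart is zero. We claim that
\begin{equation}\label{eq:indep}
\textstyle\sum_an_a\,dg_a\neq0\text{ on }\Delta.
\end{equation}
If $(n_a)$ is supported by the chart at a point of $\Sigma$, this is Lemma~\ref{le:charts}~(a). Otherwise, the sum is a
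non-constant affine function of the $\lambda_i$, by the Vandermonde determinant.

Let $\she_j$ be the restriction to the axis of the connection $\she(\shm)$ in the chart at $s_j$, and set
$\she=\bigoplus_j\she_j$. Let $r_a$ be the rank of $V'$ on the sheet $a$. The function $g=2\sum_ar_ag_a$ is single-valued and
bounded, hence holomorphic on $\Delta$. Set
\[
\shf=\bigoplus\she_{j_1}\otimes\dots\otimes\she_{j_m}\,e^{-g/\hbar}\subset\she^{\otimes m}e^{-g/\hbar},
\]
where the sum is over the sequences in which each $j$ occurs $2\sum_{a\text{ at }s_j}r_a$ times.

Since $nm$ is even, Proposition~\ref{pro:family} applies to each summand, for the $m$-th power of the datum. It gives an
HL-structure on $\DR(\shf)$. A sequence of sheets in which $a$ occurs $m_a$ times has exponent $\sum(m_a-2r_a)g_a$. By
\eqref{eq:indep}, after shrinking $\Delta$, this exponent has no critical point on $\Delta^*$ unless $m_a=2r_a$ for all $a$.
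After rescaling and twisting the structure on $\DR(\shf)$, we thus get an isomorphism of HL-structures
\[
\DR(\shf)\vert_{\Delta^*}\simeq D'[1],
\]
where $D'$ is defined like $D$, with the curves above the axes in place of $\tilde C$.

Let us compare $D$ and $D'$. On a branch, let $\zeta=z+O(z^2)$ be the coordinate on $\tilde C$ in which $f$ is given by
$x_1=\zeta^e$. It exists by \eqref{eq:jet}. The two curves are
\begin{equation}\label{eq:arcs}
(z,y)=(\zeta+O(\zeta^2),O(\zeta))\quad\text{and}\quad(z,y)=(\zeta,0).
\end{equation}
For small $\zeta\neq0$, the segment joining these points lies in $\{z\neq0\}$. Parallel transport along it identifies the local
systems $D$ and $D'$, together with their rational structures, $N$ and $S$.

It also identifies the limit Hodge filtrations. To see this, let $B$ be a product of the normalizations of $m$ branches, let
$\gamma$ be its projection to the $x$-space, and let $g_B$ be the sum of the primitives of $\xi\,dx$ on the factors. Apply
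Proposition~\ref{pro:family} to $(\gamma,g_B)$ on $B^\circ=\{z_1\cdots z_m\neq0\}$. Since $\gamma$ is \'etale there, only the
tautological sheet is of the first kind. So the pull-back of $V^{(m)}$ to $B^\circ$ extends to a mixed Hodge module on $B$, and it
is admissible \cite[Th.~3.27]{Sa2}. After a ramification making the monodromy unipotent, its Hodge filtration extends to
subbundles of the canonical extension \cite[Prop.~1.11.3]{Ka}. The limit along an arc then depends only on the leading terms of
the $z_i$ and on the limit point. These agree for the arcs \eqref{eq:arcs}.

By Lemma~\ref{le:glue}, $D$ extends to an HL-module on $\Delta$ with perverse sheaf $\DR(\shf)$.

\medskip\noindent
(d) \emph{Extension at infinity in the conic case.}
After a ramification $\beta^{-1}=b^e$, each sheet of $f$ has the form $b^{-\nu}\cdot c_0(b)$, with $\nu\geq0$ and $c_0$ a
holomorphic arc in $\Lambda^\circ$. By Lemma~\ref{le:conic}, $D$ is admissible at $\infty$. On each summand
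$V_{c_1}\otimes\dots\otimes V_{c_m}$ we have $N=\sum N_i$ and $N_\Delta=\sum\nu_iN_i$, with rational $\nu_i\geq0$. The operator $N_i$
acts on the $i$-th factor only. So the monodromy filtration of $N+\epsilon N_\Delta$ is the tensor product of those of the $N_i$,
for every $\epsilon\geq0$. By Lemma~\ref{le:cap}, the intermediate extension of $D$ at $\infty$ is an HL-module.

Gluing (b), (c) and (d), we obtain a perverse sheaf $Q$ on $\PP^1$ which extends $D[1]$ and has an HL-structure.

\medskip\noindent
(e) \emph{The determinant.}
We embed exterior powers in tensor powers. The lines $\bigl(\det\bigoplus_cV'_c\bigr)^{\otimes2}$ form a local subsystem
$D_\shn\subset D$ of rank one.

On a disc as in (c), $\shn$ defines a subconnection $\she'\subset\she$ of rank $r$, which is locally a direct summand as a module
by Lemma~\ref{le:finite}. The ring $\sho^\hbar_{\Delta,0}$ is principal, so $(\det\she')e^{-g/2\hbar}$ has a generator. Let $\omega$
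be the connection form in this generator. Near a point of $\Delta^*$ there is a flat generator, so $\omega=-du/u$ there for a unit
$u$. Hence $\omega$ contains no negative power of $\hbar$. Multiplying by $\exp(-\int\omega)$, we get a flat generator $\delta$ on
$\Delta$. Then $\delta\otimes\delta$ is a flat section of $\shf$ which generates $D_\shn$ on $\Delta^*$.

It follows that $D_\shn$ has trivial monodromy at all points of $R\setminus\{\infty\}$, hence is constant. Its generator extends to a
non-zero morphism $v\colon\cor_{\PP^1}[1]\to Q$, that is, to a non-zero element of $H^{-1}(\PP^1;Q)$. Let $\ell_0$ be the class of a
point of $\PP^1$. By Theorem~\ref{th:saito}, $\ell_0v\neq0$ in $H^1(\PP^1;Q)$. The dual of this space is
$\operatorname{Hom}(Q,\cor_{\PP^1}[1])$. Therefore there is a morphism
\[
v^*\colon Q\to\cor_{\PP^1}[1]\quad\text{such that}\quad v^*\circ v={\rm id}.
\]

\medskip\noindent
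(f) \emph{The projector.}
We use the following construction. Let $E'$ be a direct summand of rank $r$ of a projective module $E$, and let
$\alpha\colon\bigwedge^rE\to\det E'$ be a retraction. Then the formula
\[
\eta\wedge P(u)=\alpha(\eta\wedge u)\qquad\text{for all }\eta\in\textstyle\bigwedge^{r-1}E'
\]
defines a projector $P$ of $E$ onto $E'$.

For $\beta\notin R$, take $E=\bigoplus_cV_c$ and $E'=\bigoplus_cV'_c$. Extend $v^*$ by zero to the other summands of $E^{\otimes m}$.
For a generator $\delta$ of $\det E'$, set
\begin{equation}\label{eq:alpha}
\alpha(u)=\frac{v^*(u\otimes\delta)}{v^*(\delta\otimes\delta)}\,\delta.
\end{equation}
This retraction commutes with the independent scalings of the $V_c$. Hence $P=\bigoplus_cP_c$, where $P_c$ is a projector of $V_c$
onto $V'_c$ which is independent of the orientations. The $P_c$ form a section of the local system $\send(V)$ on $C\cap\Lambda^\circ$
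deprived of finitely many points. By \eqref{eq:lef}, it extends to an endomorphism $P$ of $\shm$ on $\Lambda^\circ$, which is a
projector onto $\shn$.

Let $s\in C\cap\Sigma$ and consider the disc of (c) around $\beta_s$. By Lemma~\ref{le:finite}~(ii) and Theorem~\ref{th:KS}~(ii), the
morphism $v^*\colon\DR(\shf)\to\cor_\Delta[1]$ is induced by a flat linear form $\shf\to\sho^\hbar_\Delta$, defined also at the center.
On $\Delta^*$, this form vanishes on the summands with non-constant exponent. Formula \eqref{eq:alpha}, applied to $\she'\subset\she$,
thus gives a projector of $\she$ on the whole disc. On $\Delta^*$ it is the parallel transport of $\bigoplus_cP_c$ from $\tilde C$ to the
axes, that is, the restriction of $P$ to the axes. By Lemma~\ref{le:charts}~(b), $P$ extends near $s$.

By Lemma~\ref{le:extend}, $P$ extends to an endomorphism of $\shm$. The morphisms $\shm\to\shm/\shn$ and $\shn\to\shm$ induced by $P$ and
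by $1-P$ vanish on $\Lambda^\circ$. They vanish everywhere, since a non-zero holonomic module has a support of dimension $n$. So $P$ is a
projector onto $\shn$.\qed

\section{Convolution on projective symplectic manifolds}\label{section:kernels}

In this section the manifolds $\stx$ and $\stx_i$ are projective. We write $\stx^a$ for $\stx$ with the opposite symplectic form.

\begin{definition}
A holonomic $\W_\stx$-module is \emph{of geometric origin} if it is a finite direct sum of direct summands of modules $H^i(\shk)$ attached
to data on $\stx$.
\end{definition}

The modules $\shc_L$ are of geometric origin. By Theorem~\ref{th:main}, modules of geometric origin are semisimple, so the class is stable
under subquotients. The diagonal bimodule of $\stx_2$ is the canonical module of the diagonal $\Delta_{\stx_2}$. Hence the convolution of
\cite{K-S2} may be written
\[
\shm\circ\shn=Rp_{13*}\rhom_{\W_{\stx_2^a\times\stx_2}}
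(\shc_{\Delta_{\stx_2}},\shm\boxtimes\shn)[\dim\stx_2].
\]

\begin{theorem}\label{th:kernels}
Let $\shm$ and $\shn$ be modules of geometric origin on $\stx_1\times\stx_2^a$ and $\stx_2\times\stx_3^a$, and let $\ell$ be an ample class
on $\stx_2$.
\bnum
\item For $i\geq0$, the morphism $\ell^i\colon H^{-i}(\shm\circ\shn)\to H^i(\shm\circ\shn)$ is an isomorphism, and
$\shm\circ\shn\simeq\bigoplus_iH^i(\shm\circ\shn)[-i]$.
\item The modules $H^i(\shm\circ\shn)$ are of geometric origin, hence semisimple.
\enum
\end{theorem}
\begin{proof}
We may assume that $\shm$ and $\shn$ are direct summands of cohomology modules attached to data $(L,M)$ and $(L',M')$.

(i) For an oriented Lagrangian $T\subset\stx_1\times\stx_3^a$, we have
\[
\shp_T(\shm\circ\shn)\simeq Rp_{13*}\shp_{T\times\Delta_{\stx_2}}(\shm\boxtimes\shn).
\]
The perverse sheaf on the right is a direct summand of one with an HL-structure. We conclude as for Theorem~\ref{th:main}~(i) and~(ii).

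(ii) By Theorem~\ref{th:main}~(ii), a shift of $\shm\circ\shn$ is a direct summand of the complex attached to
$(L\times L',M\times M'\times\Delta_{\stx_2})$. This pair is a datum, because $Z\times_{\stx_2}Z'$ is projective.
\end{proof}

\begin{corollary}\label{cor:ext}
Let $\dim\stx=2n$ and let $\ell$ be an ample class on $\stx$. Let $\shm$ and $\shn$ be $\W_\stx$-modules of geometric origin. Then the dual
of $\shm$ is of geometric origin, and for $i\geq0$
\[
\ell^i\colon\Ext^{n-i}_{\W_\stx}(\shm,\shn)\isoto\Ext^{n+i}_{\W_\stx}(\shm,\shn).
\]
\end{corollary}
\begin{proof}
The dual of $\shc_L$ is the canonical module of $L$ in the opposite manifold \cite{G-S}, and duality commutes with proper convolution
\cite[Th.~3.3.3]{K-S2}. So the dual $\shm^*$ is of geometric origin. Apply Theorem~\ref{th:kernels} to
$\shm^*\circ\shn\simeq\operatorname{RHom}_{\W_\stx}(\shm,\shn)[n]$.
\end{proof}

\begin{remark}
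(i) For $\shd$-modules on projective manifolds, the decomposition theorem holds for all semisimple holonomic modules, as conjectured by
Kashiwara and proved by Mochizuki \cite{Mo}. We do not know whether Theorem~\ref{th:kernels}~(i), and the semisimplicity in (ii), extend to
all semisimple holonomic $\W$-modules.

(ii) Our results concern the formal ring. The proof uses Theorem~\ref{th:KS} for singular supports, and we make no claim for the ring with
growth conditions considered in \cite{K-S1}.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BBD} A.~Beilinson, J.~Bernstein and P.~Deligne,
{\em Faisceaux pervers,} Ast\'erisque {\bf 100} (1982).

\bibitem{BBDJS} C.~Brav, V.~Bussi, D.~Dupont, D.~Joyce and B.~Szendr\H{o}i,
{\em Symmetries and stabilization for sheaves of vanishing cycles,}
J. Singul. {\bf 11} p.~85--151 (2015).

\bibitem{Bu} V.~Bussi,
{\em Categorification of Lagrangian intersections on complex symplectic manifolds using
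perverse sheaves of vanishing cycles,} arXiv:1404.1329.

\bibitem{CKS} E.~Cattani, A.~Kaplan and W.~Schmid,
{\em $L^2$ and intersection cohomologies for a polarizable variation of Hodge structure,}
Invent. Math. {\bf 87} p.~217--252 (1987).

\bibitem{DGS} A.~D'Agnolo, S.~Guillermou and P.~Schapira,
{\em Regular holonomic $\shd[[\hbar]]$-modules,} Publ. RIMS {\bf 47} p.~221--255 (2011).

\bibitem{D-S} A.~D'Agnolo and P.~Schapira,
{\em Quantization of complex Lagrangian submanifolds,} Adv. Math. {\bf 213} p.~358--379 (2007).

\bibitem{DMSS} B.~Davison, D.~Maulik, J.~Sch\"urmann and B.~Szendr\H{o}i,
{\em Purity for graded potentials and quantum cluster positivity,}
Compos. Math. {\bf 151} p.~1913--1944 (2015).

\bibitem{De1} P.~Deligne,
{\em Th\'eor\`eme de Lefschetz et crit\`eres de d\'eg\'en\'erescence de suites spectrales,}
Publ. Math. IH\'ES {\bf 35} p.~107--126 (1968).

\bibitem{De2} P.~Deligne,
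{\em Th\'eorie de Hodge II,} Publ. Math. IH\'ES {\bf 40} p.~5--57 (1971).

\bibitem{G-M} M.~Goresky and R.~MacPherson,
{\em Stratified Morse Theory,} Springer-Verlag (1988).

\bibitem{G-S} S.~Gunningham and P.~Safronov,
{\em Deformation quantization and perverse sheaves,} arXiv:2312.07595.

\bibitem{Ka} M.~Kashiwara,
{\em A study of variation of mixed Hodge structure,} Publ. RIMS {\bf 22} p.~991--1024 (1986).

\bibitem{K-S1} M.~Kashiwara and P.~Schapira,
{\em Constructibility and duality for simple holonomic modules on complex symplectic manifolds,}
arXiv:math/0512047.

\bibitem{K-S2} M.~Kashiwara and P.~Schapira,
{\em Deformation quantization modules,} Ast\'erisque {\bf 345} (2012).

\bibitem{K-V} M.~Kashiwara and K.~Vilonen,
{\em Microdifferential systems and the codimension-three conjecture,}
Ann. of Math. {\bf 180} p.~573--620 (2014).

\bibitem{Ko} M.~Kontsevich,
{\em Deformation quantization of algebraic varieties,} Lett. Math. Phys. {\bf 56} p.~271--294 (2001).

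\bibitem{Ku-S} T.~Kuwagaki and T.~Saito,
{\em Hodge microsheaves on cotangent bundles and plumbings,} arXiv:2502.04148.

\bibitem{Ma} D.~Massey,
{\em The Sebastiani-Thom isomorphism in the derived category,}
Compos. Math. {\bf 125} p.~353--362 (2001).

\bibitem{M-W} M.~McBreen and B.~Webster,
{\em Homological mirror symmetry for hypertoric varieties I,} arXiv:1804.10646.

\bibitem{Ml} B.~Mladenov,
{\em Differential graded categories in holomorphic symplectic geometry,} arXiv:2604.06630.

\bibitem{Mo} T.~Mochizuki,
{\em Wild harmonic bundles and wild pure twistor $D$-modules,} Ast\'erisque {\bf 340} (2011).

\bibitem{P-S} P.~Polesello and P.~Schapira,
{\em Stacks of quantization-deformation modules on complex symplectic manifolds,}
Int. Math. Res. Notices {\bf 49} p.~2637--2664 (2004).

\bibitem{S-S} C.~Sabbah and M.~Saito,
{\em Kontsevich's conjecture on an algebraic formula for vanishing cycles of local systems,}
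Algebr. Geom. {\bf 1} p.~107--130 (2014).

\bibitem{Sa1} M.~Saito,
{\em Modules de Hodge polarisables,} Publ. RIMS {\bf 24} p.~849--995 (1988).

\bibitem{Sa2} M.~Saito,
{\em Mixed Hodge modules,} Publ. RIMS {\bf 26} p.~221--333 (1990).

\end{thebibliography}
\end{document}
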